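\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,thmtools,mathtools}
\usepackage{enumitem}
\usepackage{tikz-cd}
\usetikzlibrary{decorations.pathmorphing}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{introthm}{Theorem \ref{thm_main}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{prob}{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\FPdim}{\operatorname{FPdim}}
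\newcommand{\id}{\operatorname{id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\Alt}{\mathfrak{A}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sslash}{/\mkern-6mu/}
\newcommand{\unit}{\mathbf{1}}

\begin{document}

\title[Semisimple Hopf Algebras beyond Twists and Extensions]{Semisimple Hopf Algebras beyond Twists and Extensions of Group Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct semisimple complex Hopf algebras that cannot be obtained from group algebras by duals, twists and extensions. This answers a question of Andruskiewitsch in the negative. The answer stays negative if one starts from all group-theoretical Hopf algebras and also allows Morita equivalence. In fact, there are infinitely many Morita classes that are not group-theoretical and consist entirely of simple Hopf algebras.

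We use a strategy of Galindo, Lentner and M\"oller: form a crossed extension in a large ambient category, where it is of Tambara-Yamagami type, and then condense. Our ambient category is a wreath product of Tambara-Yamagami categories, graded by an alternating group. We show that every normal Hopf subalgebra amounts to a condensation by a stable isotropic subgroup.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents


\section{Introduction}

Semisimple Hopf algebras are the quantum counterparts of finite groups. They describe fusion categories with a fibre functor and, in the unitary case, irreducible subfactors of depth~$2$ and finite index. The basic examples are group algebras, and the standard ways of producing further ones are to dualise, to twist the product or the coproduct, and to form extensions.

\medskip

This article is concerned with the question whether these operations suffice: \emph{can every semisimple complex Hopf algebra be obtained from group algebras by finitely many duals, twists and extensions?} The question goes back to Andruskiewitsch \cite{And02} and is taken up again in \cite{And14}. We call the Hopf algebras obtained in this way \emph{constructible}.

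The answer is positive in dimension less than $60$ \cite{Nat07}. A Hopf algebra that is not a proper extension is called \emph{simple}. Noncommutative, noncocommutative simple examples were found in \cite{Nik98,GN07}, but they are twists of group algebras. In another direction, Nikshych \cite{Nik08} used Tambara-Yamagami categories to obtain the first semisimple Hopf algebras that are not group-theoretical; these are constructible as well, being extensions. The new infinite families of fusion categories in \cite{RW26,GSY26} have irrational dimensions and hence no fibre functors. To our knowledge, no semisimple Hopf algebra has so far been shown not to be constructible.

\medskip

We give such an example in dimension $360$ (see \autoref{prop_360}). It is, however, still Morita equivalent to a group algebra, meaning that the two representation categories have the same Drinfeld centre. One may therefore suspect that the list of operations was merely too short. So we call a Hopf algebra \emph{weakly constructible} if it is obtained from arbitrary group-theoretical Hopf algebras by the above operations together with Morita equivalence (see \autoref{def_constructible}). Our main result is that this is not enough either.

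\begin{introthm}
Let $n\geq18$ with $n\equiv6\pmod{12}$, and let $p>n$ be a prime.
\begin{enumerate}
\item The data in \autoref{sec_wreath} define a semisimple Hopf algebra of dimension $p^{n!/8}\,n!/2$ that is not weakly constructible.
\item There is a semisimple Hopf algebra $H_0$ of dimension $p^j\,n!/2$, for some $1\leq j\leq n!/8$, such that $H_0$ is not group-theoretical and every Hopf algebra Morita equivalent to $H_0$ is simple.
\end{enumerate}
\end{introthm}

These Hopf algebras are weakly group-theoretical. Thus, the theorem does not decide whether all semisimple Hopf algebras have that property (Question~2 in \cite{ENO11}). It does show that a positive answer to that question would not reduce semisimple Hopf algebras to groups by the operations above.

\medskip

The method comes from \cite{GLM24b}, which builds on \cite{GLM24a}. There, a $\Z_2$-crossed extension of a pointed category is found by passing to a much larger pointed category, whose extension is a plain Tambara-Yamagami category, and using that crossed extensions commute with condensation. We apply this to the alternating group $G=\Alt_n$:
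\begin{equation*}
\begin{tikzcd}[column sep=6.5em]
\Vect_A^Q
\arrow[rightsquigarrow]{d}{\text{cond.}}
\arrow[hookrightarrow]{r}{\text{$G$-crossed ext.}}
&
\cC
\arrow[rightsquigarrow]{d}{\text{cond.}}
\arrow[mapsto]{r}{\sslash G}
&
\cZ(\Rep H)
\arrow[rightsquigarrow]{d}{\text{cond.}}
\\
\Vect_{U^\perp/U}^Q
\arrow[hookrightarrow]{r}{\text{$G$-crossed ext.}}
&
\cC'
\arrow[mapsto]{r}{\sslash G}
&
\cZ(\Rep H_0)
\end{tikzcd}
\end{equation*}
The ambient category in the top row is finite in our case. It is assembled from many copies of one Tambara-Yamagami category, and is explicit enough to write down a fibre functor. We then prove that a normal Hopf subalgebra can do nothing but move us down in this diagram, along a $G$-stable isotropic subgroup $U\subset A$. Since $A$ has no $G$-stable Lagrangian subgroup, the descent never arrives at a group-theoretical Hopf algebra.

Two further ingredients are borrowed. The use of a Tambara-Yamagami category for an anisotropic plane is taken from \cite{Nik08} (see also \cite{GNN09}), and our fibre functor is modelled on Ostrik's description of the group-theoretical ones \cite{Ost03}.


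\subsection*{Outline}

In \autoref{sec_groups}, we collect what we need about factorisations of alternating groups.

In \autoref{sec_crossed}, we study \'etale algebras in gaugings of pointed categories.

In \autoref{sec_hopf}, we translate the result into a statement about normal Hopf subalgebras and, as a first application, obtain the example of dimension $360$.

In \autoref{sec_wreath}, we define the Hopf algebras coming from wreath products and state \autoref{thm_main}, which we prove in \autoref{sec_proof}.


\subsection*{Notation}

We work over $\C$ and set $\e(x)=e^{2\pi\mathrm{i}x}$. All groups are finite, and $\Sym_n$ and $\Alt_n$ are the symmetric and alternating groups. Gradings of fusion categories are faithful. If $\cC$ is graded by $G$ and $I\subset G$ is a subset, then $\cC_I=\bigoplus_{g\in I}\cC_g$. The simple objects of $\Vect_G$ are $\C_g$, $g\in G$.

Hopf algebras are finite-dimensional and semisimple, with counit $\varepsilon$ and antipode $S$. We write $h_1\otimes h_2$ for coproducts and $x_{-1}\otimes x_0$ for left coactions. Our general references are \cite{Mon93,EGNO15}.


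\section{Factorisations of Alternating Groups}\label{sec_groups}

A \emph{factorisation} of a group $G$ is a pair of proper subgroups $F_1,F_2$ with $G=F_1F_2$. It is \emph{exact} if $F_1\cap F_2=1$. In that case, $F_1\cap gF_2g^{-1}=1$ for all $g\in G$, as one sees by writing $g=f_1f_2$.

The exact factorisations of alternating groups were determined in \cite{WW80}. We need the following case, whose short derivation we include.

\begin{lem}\label{lem_noexact}
If $n\equiv6\pmod{12}$, then $\Alt_n$ has no exact factorisation.
\end{lem}
\begin{proof}
Suppose that $\Alt_n=F_1F_2$ is exact. First, let $n=6$. One factor, say $F_1$, has order divisible by $5$, and so $|F_1|\in\{5,10,60\}$. The first case is impossible because $\Alt_6$ has no subgroup of index $5$. In the other cases, both factors have even order. This is impossible because all involutions of $\Alt_6$ are conjugate.

Now, let $n\geq18$. By Theorem~D in \cite{LPS90}, after possibly exchanging the factors, there is a $k$ with $1\leq k\leq5$ such that $\Alt_{n-k}\subset F_1\subset\Sym_{n-k}\times\Sym_k$ and $F_2$ is transitive on $k$-element subsets. An element of $F_2$ with at least $k$ fixed points is then conjugate into $\Alt_{n-k}$, and hence trivial. As $F_2$ is transitive on an even number of points, it contains an involution. This involution is an even permutation and $n\equiv2\pmod4$, so it has at least two fixed points. Thus, $k\geq3$.

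We use the classical results in Sections~7.6 and~9.4 of \cite{DM96}. If $F_2$ is not $k$-transitive, then, by the theorems of Livingstone-Wagner and Kantor, either $k=3$ and $4\mid n$, or $k=4$ and $n\in\{9,33\}$. So $F_2$ is $k$-transitive, and hence sharply $k$-transitive. For $k\in\{4,5\}$, this forces $n\leq12$ by a theorem of Jordan. For $k=3$, Zassenhaus's theorem states that $q=n-1$ is a prime power and that $F_2=\mathrm{PGL}_2(q)$ unless $q$ is a square. Here, $q\equiv2\pmod3$ is not a square. But $\mathrm{PGL}_2(q)$ contains an $n$-cycle, which is odd.
\end{proof}

On the other hand, these groups have factorisations that are very close to being exact.

\begin{lem}\label{lem_factorisation}
Let $n\equiv6\pmod{12}$. There is a factorisation $\Alt_n=F_1F_2$ with $F_1\cong\Alt_{n-1}$ and $F_2\cong\Sym_4\times\Z_{n/6}$ such that:
\begin{enumerate}
\item $F_{12}\coloneqq F_1\cap F_2$ is isomorphic to $\Z_2\times\Z_2$.
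\item There is a $2$-cocycle $\beta\in Z^2(F_2,\C^\times)$ whose restriction to $F_{12}$ represents the nontrivial class in $H^2(F_{12},\C^\times)\cong\Z_2$.
\item If $n\geq18$, there is an element $t\in\Alt_n$ of order $8$ with no conjugate in $F_1\cup F_2$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $F_2$ act on the $n$ pairs consisting of a $2$-element subset of $\{1,2,3,4\}$ and an element of $\Z_{n/6}$. The action is faithful and transitive. It is by even permutations, since a transposition in $\Sym_4$ moves exactly four of the six subsets and $n/6$ is odd. Let $F_1$ be the stabiliser of $(\{1,2\},0)$ in $\Alt_n$. Then $\Alt_n=F_1F_2$ and $F_{12}=\langle(1\,2),(3\,4)\rangle$.

We take for $\beta$ the cocycle of a Schur double cover of $\Sym_4$, in which the lifts of disjoint transpositions anticommute.

Finally, let $t$ consist of one $8$-cycle and $(n-8)/2$ transpositions. As $(n-8)/2$ is odd, $t$ is even. It has no fixed point, and $F_2$ has no element of order $8$.
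\end{proof}

Note that $\Z_2\times\Z_2$ has exactly one irreducible projective representation for the nontrivial class.


\section{Crossed Extensions and Condensation}\label{sec_crossed}

This section contains the categorical part of the argument. After recalling condensation, we consider equivariantisations of $G$-crossed extensions of pointed categories. For suitable $G$, we show that of two complementary \'etale algebras, one always comes from the pointed part.


\subsection{\'Etale Algebras}

An algebra $R$ in a fusion category is \emph{connected} if $\Hom(\unit,R)=\C$. In a braided fusion category $\cZ$, it is \emph{\'etale} if it is commutative and separable. For a connected \'etale algebra $R$, the \emph{condensation} $\cZ_R^\loc$ is the braided category of local modules inside the category $\cZ_R$ of all $R$-modules. It is nondegenerate if $\cZ$ is. Condensation is transitive: for connected \'etale algebras $R\subset R'$,
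\begin{equation}\label{eq_transitive}
(\cZ_R^\loc)_{R'}^\loc\cong\cZ_{R'}^\loc.
\end{equation}
For these facts, see \cite{FFRS06} and Section~3 of \cite{DMNO13}.

A \emph{discriminant form} is a finite, abelian group $A$ with a nondegenerate quadratic form $Q\colon A\to\C^\times$. It defines a nondegenerate pointed braided category $\Vect_A^Q$. A subgroup $U$ is \emph{isotropic} if $Q|_U=1$, and \emph{Lagrangian} if in addition $U=U^\perp$. The connected \'etale algebras in $\Vect_A^Q$ are the algebras $\C[U]=\bigoplus_{u\in U}\C_u$ for isotropic $U$, and the condensation by $\C[U]$ is $\smash{\Vect_{U^\perp/U}^Q}$.

For a fusion subcategory $\cB\subset\cF$, the relative centre $\cZ_\cB(\cF)$ consists of the objects of $\cF$ equipped with a half-braiding with the objects of $\cB$.

\begin{prop}[\cite{DMNO13}, Theorem~4.10 and its proof]\label{prop_DMNO}
The right adjoint of the forgetful functor $\cZ(\cF)\to\cZ_\cB(\cF)$ sends $\unit$ to a connected \'etale algebra $R$ with $\cZ(\cF)_R\cong\cZ_\cB(\cF)$ and $\cZ(\cF)_R^\loc\cong\cZ(\cB)$.
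\end{prop}

The last equivalence also follows by comparing two descriptions of the centre of $\cZ_\cB(\cF)$. It is $\cZ(\cF)\boxtimes(\cZ(\cF)_R^\loc)^\rev$ by Corollary~3.30 in \cite{DMNO13}, and it is $\cZ(\cF)\boxtimes\cZ(\cB)^\rev$ because $\cZ_\cB(\cF)$ is the dual category of the $\cF$-$\cB$-bimodule $\cF$.

We shall also use the following standard property of algebras in graded categories.

\begin{lem}\label{lem_graded}
Let $P=\bigoplus_{g\in G}P_g$ be a connected separable algebra in a $G$-graded fusion category $\cC$. Then $P_1$ is separable, $N=\{g\in G\mid P_g\neq0\}$ is a subgroup, and $\FPdim(P)=|N|\FPdim(P_1)$.
\end{lem}
\begin{proof}
The left $\cC$-module category $\cC_P$ is semisimple and contains the simple object $M=P$. The algebra $P_1$ is the internal endomorphism algebra of $M$ with respect to $\cC_1$, and so it is separable. Put $r_g=\sum_{V\in\Irr(\cC_g)}\FPdim(V)[V]$. Since $\Hom_\cC(V,P)=\Hom_P(V\otimes M,M)$, the number $\FPdim(P_g)$ is the coefficient of $[M]$ in $r_g[M]$.

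Partition $\Irr(\cC_P)$ into classes according to the indecomposable $\cC_1$-module subcategories. If $x$ runs over one class $O$ and $V$ over $\cC_g$, then the constituents of the objects $V\otimes x$ again form one class $gO$, because $V'\otimes V^*\in\cC_1$ for $V,V'\in\cC_g$. This defines an action of $G$ on the classes. Let $O$ be the class of $M$. If $gO\neq O$, then $P_g=0$.

Suppose that $gO=O$. We have $[V]r_g=\FPdim(V)r_g$ for $V\in\cC_1$ and $\FPdim(r_g)=\FPdim(r_1)$; see the proof of Theorem~3.5.2 in \cite{EGNO15}. Hence, $r_g[M]$ and $r_1[M]$ are both Frobenius-Perron eigenvectors for the action of $\cC_1$ on the span of $O$, and they have the same dimension. So they coincide, and $\FPdim(P_g)=\FPdim(P_1)$. In particular, $N$ is the stabiliser of $O$.
\end{proof}


\subsection{Gaugings of Pointed Categories}

We recall the following from Section~4.4 of \cite{DGNO10}. Let $\cC$ be a braided $G$-crossed extension of a nondegenerate braided fusion category $\cC_1$. Its equivariantisation $\cZ=\cC\sslash G$ is nondegenerate of dimension $|G|^2\FPdim(\cC_1)$ and contains $\Rep(G)$. We denote the forgetful tensor functor by $\Phi\colon\cZ\to\cC$, and call the set of $g\in G$ with $\Phi(Y)_g\neq0$ the \emph{support} of $Y\in\cZ$. The double braiding of $Y$ with $V\in\Rep(G)$ acts on $\Phi(Y)_g\otimes V$ as $\id\otimes g$. Hence,
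\begin{equation}\label{eq_support}
\text{$Y$ centralises $V$}\iff\text{the support of $Y$ acts trivially on $V$}.
\end{equation}
Conversely, a nondegenerate braided fusion category $\cZ$ containing $\Rep(G)$ is of this form. Namely, $\cC=\cZ_E$ and $\cC_1=\cZ_E^\loc$ for the algebra of functions $E=\Fun(G)$, and $G$ acts through automorphisms of $E$.

\begin{defi}
Let $p$ be an odd prime not dividing $|G|$, and let $(A,Q)$ be a discriminant form of $p$-power order. A \emph{$(G,p)$-gauging} of $A$ is a category $\cC\sslash G$, where $\cC$ is a braided $G$-crossed extension of $\Vect_A^Q$. We call it \emph{nonmetabolic} if $A$ has no Lagrangian subgroup that is stable under the resulting action of $G$.
\end{defi}

Reversing the braiding of a gauging only replaces $Q$ by $Q^{-1}$, and so preserves these notions. The next lemma is the instance of the commutation of crossed extensions with condensation \cite{GLM24a,GLM24b} that we need.

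\begin{lem}\label{lem_commute}
Let $\cZ$ be a $(G,p)$-gauging of $A$ and $Y\in\cZ$ a connected \'etale algebra with $\Phi(Y)=\C[U]$ for a $G$-stable isotropic subgroup $U\subset A$. Then $\cZ_Y^\loc$ is a $(G,p)$-gauging of $U^\perp/U$, with the induced action of $G$. If $\cZ$ is nonmetabolic, then so is $\cZ_Y^\loc$.
\end{lem}
\begin{proof}
By \eqref{eq_support}, $Y$ centralises $\Rep(G)$. Its largest subobject in $\Rep(G)$ is $\unit$. Therefore, $V\mapsto V\otimes Y$ is a fully faithful braided functor $\Rep(G)\to\cZ_Y^\loc$, and $E\otimes Y$ is connected \'etale. Applying \eqref{eq_transitive} twice, we obtain
\begin{equation*}
(\cZ_Y^\loc)_{E\otimes Y}^\loc\cong\cZ_{E\otimes Y}^\loc\cong(\cZ_E^\loc)_{E\otimes Y}^\loc\cong(\Vect_A^Q)_{\C[U]}^\loc\cong\Vect_{U^\perp/U}^Q.
\end{equation*}
The simple object labelled by $a+U$ restricts to the $E$-module $\bigoplus_{u\in U}\C_{a+u}$, and restriction commutes with twisting by automorphisms of $E$. So the action on $U^\perp/U$ is the induced one. Finally, the preimage in $U^\perp$ of a $G$-stable Lagrangian subgroup of $U^\perp/U$ is a $G$-stable Lagrangian subgroup of $A$.
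\end{proof}

The following criterion is a variant of those in \cite{Nik08,GNN09}.

\begin{lem}\label{lem_notGT}
A nonmetabolic $(G,p)$-gauging is not the centre of a group-theoretical fusion category.
\end{lem}
\begin{proof}
The centre of a group-theoretical category is the centre of a pointed one, and so it contains a Tannakian subcategory equal to its own centraliser. By Theorem~5.10 in \cite{DGNO10}, the de-equivariantised centraliser of a maximal Tannakian subcategory does not depend on the choice of that subcategory. Hence, in such a centre, every maximal Tannakian subcategory is its own centraliser.

Suppose that $\cC\sslash G$ has this property, and choose a maximal Tannakian subcategory $\cE\supset\Rep(G)$. By \eqref{eq_support}, $\cE\subset\cC_1\sslash G$. Hence, $\cE=\Vect_L\sslash G$ for a $G$-stable subgroup $L\subset A$, which is isotropic because $\cE$ is symmetric and $p$ is odd. From $\FPdim(\cE)^2=|G|^2|A|$ we obtain $|L|^2=|A|$, so that $L$ is Lagrangian.
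\end{proof}


\subsection{Complementary Algebras}

We first attach two subgroups to an \'etale algebra.

\begin{lem}\label{lem_structure}
Let $X$ be a connected \'etale algebra in a $(G,p)$-gauging of $A$. There are subgroups $F_X,N_X\subset G$ with the following properties:
\begin{enumerate}
\item The largest subobject of $X$ in $\Rep(G)$ is $\Fun(G/F_X)$.
\item $\FPdim(X)$ is $[G:F_X]\,|N_X|$ times a power of $p$.
\item $N_X$ is contained in the support of $X$.
\item If $F_X=G$, then $N_X$ is normal in $G$. If in addition $N_X=1$, then $\Phi(X)=\C[U]$ for a $G$-stable isotropic subgroup $U\subset A$.
\end{enumerate}
\end{lem}
\begin{proof}
The algebra $\Phi(X)$ is separable. The largest subobject of $X$ in $\Rep(G)$ is $X_0=\Hom_\cC(\unit,\Phi(X))$. This is the endomorphism algebra of the free $\Phi(X)$-module, and hence semisimple. Under $\Phi$, the braiding $X_0\otimes X\to X\otimes X_0$ becomes the flip, so $X_0$ is central in $\Phi(X)$. Thus, $X_0$ is the algebra of functions on a finite $G$-set, which is transitive because $X$ is connected. This defines $F_X$ and proves (1).

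The primitive idempotents of $X_0$ split $\Phi(X)$ into $[G:F_X]$ connected separable algebras, which $G$ permutes transitively. Let $P$ be one of them and $N_X$ the subgroup from \autoref{lem_graded}. Then (3) holds, and $\FPdim(X)=[G:F_X]\,|N_X|\FPdim(P_1)$. Applying \autoref{lem_graded} to $P_1$ and the $A$-grading of $\Vect_A^Q$ shows that $\FPdim(P_1)$ is the order of a subgroup of $A$. This proves (2).

If $F_X=G$, then $P=\Phi(X)$ satisfies $g_*P\cong P$ for all $g\in G$, so that $N_X$ is normal. If also $N_X=1$, then $P$ is a $G$-stable connected \'etale algebra in $\Vect_A^Q$.
\end{proof}

\begin{defi}
Two connected \'etale algebras $X,Y$ in a nondegenerate braided fusion category $\cZ$ are \emph{complementary} if they centralise each other, $\Hom(Y,X)$ is one-dimensional and $\FPdim(X)\FPdim(Y)=\FPdim(\cZ)^{1/2}$.
\end{defi}

\begin{ass}\label{ass_G}
The group $G$ is nonabelian and simple and has no exact factorisation.
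\end{ass}

\begin{prop}\label{prop_complementary}
Let $G$ satisfy \autoref{ass_G}, and let $X,Y$ be complementary algebras in a $(G,p)$-gauging of $A$. Then $\Phi(X)$ or $\Phi(Y)$ equals $\C[U]$ for a $G$-stable isotropic subgroup $U\subset A$.
\end{prop}
\begin{proof}
By \autoref{lem_structure}~(4), we have to show that $(F_X,N_X)$ or $(F_Y,N_Y)$ is $(G,1)$. Since $\Hom(Y,X)$ is one-dimensional, so is $\Hom_G(\Fun(G/F_Y),\Fun(G/F_X))$. This means that
\begin{equation}\label{eq_product}
G=F_XF_Y.
\end{equation}
Comparing the parts prime to $p$ in $\FPdim(X)\FPdim(Y)=|G|\,|A|^{1/2}$ yields
\begin{equation}\label{eq_orders}
[G:F_X]\,[G:F_Y]\,|N_X|\,|N_Y|=|G|.
\end{equation}
If $F_X\neq G$, then the simple group $G$ acts faithfully on $\Fun(G/F_X)$. As $Y$ centralises this subobject of $X$, its support is trivial by \eqref{eq_support}. Hence,
\begin{equation}\label{eq_implication}
F_X\neq G\implies N_Y=1,\qquad\text{and likewise}\qquad F_Y\neq G\implies N_X=1.
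\end{equation}

If both $F_X$ and $F_Y$ are proper, then \eqref{eq_orders} and \eqref{eq_implication} give $|F_X||F_Y|=|G|$. Then \eqref{eq_product} is an exact factorisation, which is excluded. If only $F_X$ is proper, then $(F_Y,N_Y)=(G,1)$ by \eqref{eq_implication}, and symmetrically if only $F_Y$ is proper. If $F_X=F_Y=G$, then $N_X$ and $N_Y$ are normal with $|N_X||N_Y|=|G|$, so one of them is trivial.
\end{proof}


\section{Normal Hopf Subalgebras}\label{sec_hopf}

We now show that a normal Hopf subalgebra produces a pair of complementary algebras. For other categorical descriptions of normality, see \cite{BN11,Gel17}. We then treat the case $A=0$, which already gives a first example.


\subsection{Descent}

For a Hopf algebra $H$, let $\cY_H$ be the category of left Yetter-Drinfeld modules, with compatibility condition and braiding
\begin{equation}\label{eq_YD}
\delta(h\cdot x)=h_1x_{-1}S(h_3)\otimes h_2\cdot x_0,\qquad c(x\otimes y)=x_{-1}\cdot y\otimes x_0.
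\end{equation}
The formula for $c$ only requires $x$ to lie in a comodule and $y$ in a module. It identifies $\cY_H$ with the centre of $\Rep(H)$ and also with the centre of the category of $H$-comodules, with half-braidings written on opposite sides in the two cases.

Two Hopf algebras are \emph{Morita equivalent} if their Yetter-Drinfeld categories are braided equivalent, cf.\ Theorem~3.1 in \cite{ENO11}. Twisting the product or the coproduct does not change $\cY_H$. Passing to the dual, opposite or coopposite Hopf algebra at most reverses its braiding. We call $H$ \emph{group-theoretical} if $\Rep(H)$ is Morita equivalent to a pointed fusion category.

If $K\subset H$ is a normal Hopf subalgebra, then $H$ is an \emph{extension} with factors $K$ and $\bar H=H/HK^+$. Both factors are semisimple, $\dim H=\dim K\cdot\dim\bar H$, and
\begin{equation}\label{eq_coinvariants}
K=\{h\in H\mid h_1\otimes\bar h_2=h\otimes\bar1\}.
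\end{equation}
We call $H$ \emph{simple} if $\C$ and $H$ are its only normal Hopf subalgebras.

\begin{defi}\label{def_constructible}
The \emph{constructible} Hopf algebras form the smallest class that contains the group algebras and is closed under duals, opposites, coopposites, twists of the product or coproduct, and extensions. The \emph{weakly constructible} ones form the smallest class that moreover contains all group-theoretical Hopf algebras and is closed under Morita equivalence.
\end{defi}

In particular, both classes are closed under tensor products and Drinfeld doubles.

\begin{lem}\label{lem_normal}
Let $K\subset H$ be a normal Hopf subalgebra. There are complementary algebras $X,Y$ in $\cY_H$ with $\FPdim(X)=\dim K$, $\FPdim(Y)=\dim\bar H$ and
\begin{equation*}
(\cY_H)_X^\loc\cong\cY_{\bar H},\qquad(\cY_H)_Y^\loc\cong\cY_K.
\end{equation*}
\end{lem}
\begin{proof}
Let $X$ be the algebra that \autoref{prop_DMNO} assigns to $\Rep(\bar H)\subset\Rep(H)$, and let $Y$ be the algebra assigned to the inclusion of $K$-comodules into $H$-comodules. The two condensations are then as stated. The remaining assertions only concern the underlying objects, which we now identify.

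For $M\in\cY_H$, the morphisms $M\to X$ correspond to the $H$-invariant functionals $\lambda$ on $M$ with $\overline{x_{-1}}\,\lambda(x_0)=\lambda(x)\bar1$ for all $x\in M$. Regard $H$ as an object of $\cY_H$ by means of the adjoint action and the coproduct. Sending $\lambda$ to the map $x\mapsto x_{-1}\lambda(x_0)$ is a bijection from all $H$-invariant functionals to $\Hom(M,H)$, with inverse $f\mapsto\varepsilon\circ f$. By \eqref{eq_coinvariants}, the additional condition on $\lambda$ says that the image lies in $K$. Hence,
\begin{equation*}
X\cong K,\qquad h\cdot k=h_1kS(h_2),\qquad\delta(k)=k_1\otimes k_2.
\end{equation*}

By semisimplicity, we may compute $Y$ with the left adjoint instead of the right adjoint. So the morphisms $Y\to M$ correspond to the vectors of $M$ that are $H$-coinvariant and $K$-invariant. By \eqref{eq_YD}, this functor is represented by
\begin{equation*}
Y\cong\bar H,\qquad h'\cdot\bar h=\overline{h'h},\qquad\delta(\bar h)=h_1S(h_3)\otimes\bar h_2,
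\end{equation*}
with universal vector $\bar1$. The coaction is well-defined, since replacing $h$ by $hk$ with $k\in K$ multiplies its right-hand side by $\varepsilon(k)$.

This gives the dimensions, whose product is $\dim H=\FPdim(\cY_H)^{1/2}$. The coinvariant vectors in $X$ are the multiples of $1$, so $\Hom(Y,X)$ is one-dimensional.

It remains to compute the double braiding. As $K$ acts trivially on $Y$, we have $c(k\otimes y)=k_1\cdot y\otimes k_2=y\otimes k$ for $k\in X$ and $y\in Y$. For the same reason, the first equation in \eqref{eq_YD} gives
\begin{equation*}
\varepsilon(k)\,y_{-1}\otimes y_0=k_1y_{-1}S(k_2)\otimes y_0.
\end{equation*}
Thus, every element $b$ of the coefficient coalgebra of $Y$ satisfies $k_1bS(k_2)=\varepsilon(k)b$, and so $kb=k_1bS(k_2)k_3=bk$, for all $k\in K$. It follows that
\begin{equation*}
c(y\otimes k)=y_{-2}\,k\,S(y_{-1})\otimes y_0=k\otimes y.
\end{equation*}
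Both braidings are the flip, so $X$ and $Y$ centralise each other.
\end{proof}

\begin{prop}\label{prop_descent}
Let $G$ satisfy \autoref{ass_G}. Suppose that $\cY_H$ is a $(G,p)$-gauging of $A$ and that $K\subset H$ is a normal Hopf subalgebra. Then the two factors $K$ and $\bar H$ can be labelled $H'$ and $H''$ in such a way that, for some $G$-stable isotropic subgroup $U\subset A$,
\begin{enumerate}
\item $\cY_{H'}$ is a $(G,p)$-gauging of $U^\perp/U$, which is nonmetabolic if $\cY_H$ is,
\item $\dim H''=|U|$.
\end{enumerate}
\end{prop}
\begin{proof}
By \autoref{prop_complementary}, $\Phi$ maps one of the two algebras in \autoref{lem_normal} to some $\C[U]$. If this algebra is $X$, take $H'=\bar H$, and otherwise take $H'=K$. Then apply \autoref{lem_commute}.
\end{proof}


\subsection{A Group-Theoretical Example}

We recall from \cite{Ost03} the fibre functors on the categories $\cF(F,\psi)$ of bimodules over a twisted group algebra $\C_\psi[F]$ in $\Vect_G$. Every indecomposable module category over $\cF(F,\psi)$ consists of the $\C_\psi[F]$-$\C_{\psi'}[F']$-bimodules for a second pair $(F',\psi')$. It has rank one if and only if $G=FF'$ and $F\cap F'$ has exactly one irreducible projective representation for the cocycle $\psi/\psi'$. In that case, $|F\cap F'|$ is a square, and the resulting Hopf algebra satisfies $\Rep(H)\cong\cF(F,\psi)$ and $\Rep(H^*)\cong\cF(F',\psi')$, the latter up to reversing the tensor product.

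\begin{prop}\label{prop_360}
There is a semisimple Hopf algebra of dimension $360$ that is not constructible.
\end{prop}
\begin{proof}
Let $G=\Alt_6$, and let $\mathfrak{G}$ be the class of Hopf algebras $H$ with $\Rep(H)\cong\cF(F,\psi)$ for some pair with $|F|\in\{24,60\}$. They have dimension $360$. The pairs $(F_1,1)$ and $(F_2,\beta)$ from \autoref{lem_factorisation} show that $\mathfrak{G}$ is not empty.

Clearly, $\mathfrak{G}$ is closed under twists of the coproduct. It is closed under coopposites and opposites, by inversion in $G$ and the antipode. It is also closed under duals. Indeed, $|F||F'|/360$ is a square and $|F'|$ divides $360$. So $|F'|\in\{6,24\}$ if $|F|=60$, and $|F'|\in\{15,60\}$ if $|F|=24$. The values $6$ and $15$ are excluded by \autoref{lem_noexact}. Consequently, $\mathfrak{G}$ is closed under twists of the product as well.

The category $\cF(F,\psi)$ contains $\Rep(F)$, and $F$ is nonabelian because $\Alt_6$ has no element of order $6$. So no member of $\mathfrak{G}$ is commutative, and dually none is a group algebra. Finally, for $H\in\mathfrak{G}$, the category $\cY_H\cong\cZ(\Vect_G)$ is a $(G,7)$-gauging of $A=0$. By \autoref{prop_descent}, $H$ is simple.

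Hence, the complement of $\mathfrak{G}$ contains all group algebras and is closed under all the operations defining the constructible Hopf algebras.
\end{proof}

These Hopf algebras are Morita equivalent to $\C[\Alt_6]$. To leave the weakly constructible class, we need a nonmetabolic gauging.


\section{Wreath Products of Tambara-Yamagami Categories}\label{sec_wreath}

We now come to the main construction. Fix $n\geq18$ with $n\equiv6\pmod{12}$ and a prime $p>n$. Let $G=\Alt_n$, and let $F_1$, $F_2$, $\beta$ and $t$ be as in \autoref{lem_factorisation}.

We embed $G$ into a group of signed permutations, in such a way that the signs can be removed on $F_1$ and on $F_2$, but not on $G$. Each sign is then realised by the noninvertible object of a Tambara-Yamagami category.


\subsection{Signed Permutations}

Let $\Omega=G/\langle t^2\rangle$, a set with $2m$ elements for $m=|G|/8=n!/16$. The fixed-point free involution $\iota(g\langle t^2\rangle)=gt\langle t^2\rangle$ commutes with the left action of $G$. This action is faithful, and so $G$ is a subgroup of the centraliser
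\begin{equation*}
W\cong\Z_2^m\rtimes\Sym_m
\end{equation*}
of $\iota$ in the symmetric group of $\Omega$. Here, $\Z_2^m$ consists of the permutations that preserve each of the $m$ orbits of $\iota$. It acts simply transitively on the \emph{transversals}, i.e.\ the subsets meeting each orbit of $\iota$ exactly once.

\begin{lem}\label{lem_transversal}
For $i=1,2$, there is an $F_i$-stable transversal $\Omega_i\subset\Omega$.
\end{lem}
\begin{proof}
Suppose that $f\in F_i$ maps $g\langle t^2\rangle$ to $gt\langle t^2\rangle$. Then $g^{-1}fg$ is an odd power of $t$ and so generates $\langle t\rangle$. Hence, $gtg^{-1}\in F_i$, contrary to the choice of $t$. So $\iota$ permutes the $F_i$-orbits without fixed points, and we take one orbit from each pair.
\end{proof}

We identify $\Sym_m\subset W$ with the stabiliser of $\Omega_1$, and define $w\in\Z_2^m$ by $w\Omega_1=\Omega_2$. Then
\begin{equation}\label{eq_conjugate}
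F_1\subset\Sym_m\quad\text{and}\quad F_2'\coloneqq w^{-1}F_2w\subset\Sym_m.
\end{equation}
We transport $\beta$ to $F_2'$.


\subsection{The Ambient Category}

Let $\Gamma$ be the additive group of $\FF_{p^2}$, with the nondegenerate symmetric bicharacter
\begin{equation*}
\sigma(a,b)=\e\bigl((ab^p+a^pb)/p\bigr).
\end{equation*}
It is anisotropic: $\sigma(a,a)=\e(2a^{p+1}/p)\neq1$ for $a\neq0$. Let
\begin{equation*}
\cT=\cT_{\bar0}\oplus\cT_{\bar1}=\Vect_\Gamma\oplus\Vect
\end{equation*}
be the $\Z_2$-graded Tambara-Yamagami category for $\sigma$ and the sign $+$ \cite{TY98}. The associator of $\cT_{\bar0}$ is trivial, and so is that of $\cT_{\bar1}$ as a left $\cT_{\bar0}$-module category.

The group $\Sym_m$ acts on $\cT^{\boxtimes m}$ by permuting the factors. The semidirect product
\begin{equation*}
\cW=\cT^{\boxtimes m}\rtimes\Sym_m,\qquad\cW_{(v,\pi)}=(\cT_{v_1}\boxtimes\dots\boxtimes\cT_{v_m})\otimes\C_\pi,
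\end{equation*}
is a $W$-graded fusion category with neutral component $\Vect_{\Gamma^m}$. Its subcategory $\cW_{\Sym_m}$ is the pointed category $\Vect_{\Gamma^m\rtimes\Sym_m}$ with trivial associator. We set
\begin{equation*}
\cD\coloneqq\cW_G,\qquad\FPdim(\cD)=p^{2m}|G|=p^{n!/8}\,n!/2.
\end{equation*}


\subsection{The Hopf Algebras}

Choose coordinates $a=(a',a'')$ on $\Gamma\cong\FF_p^2$, and put $\psi(a,b)=\e(a'b''/p)$. As an ordinary algebra, $\C_\psi[\Gamma]$ is the algebra of $p\times p$-matrices. The bicharacter $\Psi(a,b)=\prod_{j=1}^m\psi(a_j,b_j)$ on $\Gamma^m$ is $\Sym_m$-invariant. It therefore extends to the $2$-cocycle $((a,\pi),(b,\pi'))\mapsto\Psi(a,\pi b)$ on $\Gamma^m\rtimes\Sym_m$. By \eqref{eq_conjugate}, we obtain two connected separable algebras in $\cW_{\Sym_m}$,
\begin{equation*}
B=\C_\Psi[\Gamma^m\rtimes F_1]\quad\text{and}\quad B'=\C_\beta[F_2'].
\end{equation*}
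The algebra $B$ lies in $\cD$. The coset $Gw\subset W$ is stable under left multiplication by $G$ and right multiplication by $F_2'$. So we may form the categories of bimodules
\begin{equation*}
\cF={}_B\cD_B\quad\text{and}\quad\cM={}_B(\cW_{Gw})_{B'}.
\end{equation*}
Then $\cF$ is a fusion category Morita equivalent to $\cD$, and $\cM$ is a semisimple left $\cF$-module category via $\otimes_B$.

We prove in \autoref{sec_proof} that $\cM$ has exactly one simple object. Its module structure is thus a fibre functor on $\cF$, and reconstruction yields a semisimple Hopf algebra $H(n,p)$ with $\Rep(H(n,p))\cong\cF$.

\begin{thm}\label{thm_main}
Let $n\geq18$ with $n\equiv6\pmod{12}$, and let $p>n$ be a prime.
\begin{enumerate}
\item The above data define a semisimple Hopf algebra $H(n,p)$ of dimension $p^{n!/8}\,n!/2$ that is not weakly constructible.
\item There is a semisimple Hopf algebra $H_0$ of dimension $p^j\,n!/2$, for some $1\leq j\leq n!/8$, such that $H_0$ is not group-theoretical and every Hopf algebra Morita equivalent to $H_0$ is simple.
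\end{enumerate}
\end{thm}

As the dimension is a Morita invariant, varying $n$ and $p$ in (2) gives infinitely many Morita classes. The Hopf algebra $H_0$ is obtained from $H(n,p)$ by repeated condensation; we do not determine the exponent $j$.

\begin{rem}
A $(G,p)$-gauging is an equivariantisation of a graded extension of a pointed category. By the closure properties in \cite{ENO11}, the Hopf algebras in \autoref{thm_main} are therefore weakly group-theoretical. By \cite{GHR13}, they admit the structure of a Kac algebra, so the theorem also applies to finite quantum groups in the operator-algebraic sense.
\end{rem}

\begin{prob}
The simplicity of $G$ is essential in \autoref{prop_complementary}. Is every semisimple Hopf algebra of dimension $p^aq^b$, for primes $p$ and $q$, weakly constructible? Moreover, \autoref{def_constructible} does not allow passing to Hopf subalgebras or quotients. Does every weakly group-theoretical Hopf algebra arise once these operations are added?
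\end{prob}


\section{Proof of Main Theorem}\label{sec_proof}

\begin{proof}[Proof of \autoref{thm_main}]
We first verify that $H(n,p)$ is defined, then identify its Yetter-Drinfeld category, and finally apply \autoref{prop_descent}.

\smallskip

\noindent
\emph{Fibre Functor:} Let $B_0=\C_\Psi[\Gamma^m]=\C_\psi[\Gamma]^{\boxtimes m}\subset B$, and let $\cN$ be the category of left $B_0$-modules in $\cW_{Gw}$.

In $\cT_{\bar0}=\Vect_\Gamma$, the algebra $\C_\psi[\Gamma]$ has a unique simple left module $M_{\bar0}$, the free one. Its left modules in $\cT_{\bar1}=\Vect$ are the ordinary modules over a matrix algebra, so again there is a unique simple one, $M_{\bar1}$. Hence, each component $\cW_{(v,\pi)}$ contains exactly one simple left $B_0$-module,
\begin{equation*}
M_{(v,\pi)}=(M_{v_1}\boxtimes\dots\boxtimes M_{v_m})\otimes\C_\pi.
\end{equation*}
The simple objects of $\cN$ are thus the $M_{gw}$ for $g\in G$.

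Conjugation by $\C_\pi$ preserves the algebra $B_0$ for all $\pi\in\Sym_m$, and these objects have trivial associator. Therefore, $F_1\times F_2'$ acts on $\cN$ by
\begin{equation*}
(f,f')_*M=\C_f\otimes M\otimes\C_{f'^{-1}}.
\end{equation*}
Extending a $B_0$-module to a $B$-module is the same as giving it an $F_1$-equivariant structure. A commuting right $B'$-module structure is the same as a commuting $F_2'$-equivariant structure twisted by $\beta$. So $\cM$ is the equivariantisation of $\cN$ for this action, with the composition isomorphisms multiplied by a cocycle in the class $[\beta]^{\pm1}$.

The element $(f_1,w^{-1}f_2w)$ sends $M_{gw}$ to $M_{f_1gf_2^{-1}w}$. Since $G=F_1F_2$, the action on simple objects is transitive, and the stabiliser of $M_w$ is
\begin{equation*}
\{(s,w^{-1}sw)\mid s\in F_{12}\}\cong F_{12}.
\end{equation*}
By \eqref{eq_conjugate}, both $s$ and $w^{-1}sw$ lie in $\Sym_m$. They agree modulo $\Z_2^m$, and so they are equal. Hence, the stabiliser acts on $M_w=M_{w_1}\boxtimes\dots\boxtimes M_{w_m}$ by permuting equal factors, and these permutations are an equivariant structure on $M_w$ for the untwisted action.

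By the description of the simple objects of an equivariantisation (see Section~4.15 of \cite{EGNO15}), the simple objects of $\cM$ now correspond to the irreducible projective representations of $F_{12}$ for the class $[\beta|_{F_{12}}]^{\pm1}$. By \autoref{lem_factorisation}, there is exactly one. So $H(n,p)$ is defined, and its dimension is $\FPdim(\cF)=\FPdim(\cD)$.

\smallskip

\noindent
\emph{Crossed Extension:} As $\cF$ and $\cD$ are Morita equivalent, $\cY_{H(n,p)}\cong\cZ(\cD)$. By Theorems~3.3 and~3.5 in \cite{GNN09}, the relative centre $\cC=\cZ_{\cD_1}(\cD)$ is a braided $G$-crossed extension of $\cZ(\cD_1)$, and $\cZ(\cD)\cong\cC\sslash G$. Here,
\begin{equation*}
\cZ(\cD_1)=\Vect_A^Q,\qquad(A,Q)=(A_0,Q_0)^{\oplus m},\qquad A_0=\Gamma\oplus\Gamma,\qquad Q_0(a,b)=\sigma(a,b),
\end{equation*}
where we have identified $\Gamma$ with its character group through $\sigma$. Since $p>n$, this is a $(G,p)$-gauging of $A$.

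The action of $g\in G$ on $A$ is determined by the invertible $\cD_1$-bimodule category $\cD_g$. It is therefore the restriction of the action of $W$ that $\cW$ defines in the same way. The component $\cW_\pi$ for $\pi\in\Sym_m$ contains the invertible object $\C_\pi$, so $\pi$ acts by conjugation, i.e.\ by permuting the summands of $A$. The $j$-th generator of $\Z_2^m$ acts only on the $j$-th summand, by the automorphism $\tau$ belonging to the bimodule $\cT_{\bar1}$. By Section~4 of \cite{GNN09},
\begin{equation*}
\tau(a,b)=\pm(b,a),
\end{equation*}
where the sign depends on conventions and plays no role below.

\smallskip

\noindent
\emph{No Stable Lagrangian Subgroup:} The summands of $A$ are indexed by the orbits of $\iota$, i.e.\ by $G/\langle t\rangle$. The stabiliser of the base summand is $\langle t\rangle$. As $t$ exchanges the two points $\langle t^2\rangle$ and $t\langle t^2\rangle$ of $\Omega$, it acts on this summand by $\tau$. Projection to the base summand is thus an isomorphism
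\begin{equation*}
A^G\cong A_0^\tau=\{(a,\pm a)\mid a\in\Gamma\},
\end{equation*}
under which $Q$ becomes $a\mapsto\sigma(a,a)^{\pm m}$. Since $p\nmid m$ and $\sigma$ is anisotropic, $A^G$ is nonzero and contains no nonzero isotropic element.

As $p\nmid|G|$, the averaging operator $\operatorname{av}=|G|^{-1}\sum_{g\in G}g$ is the orthogonal projection of $A$ onto $A^G$. Let $L$ be a $G$-stable Lagrangian subgroup. Then $\operatorname{av}(L)\subset L\cap A^G=0$. Hence, $A^G\subset L^\perp=L$, a contradiction. So $\cY_{H(n,p)}$ is nonmetabolic.

\smallskip

\noindent
\emph{Nonconstructibility:} Let $\mathfrak{F}$ be the class of Hopf algebras $H$ such that $\cY_H$ is braided equivalent to a nonmetabolic $(G,p)$-gauging. We have just shown that $H(n,p)\in\mathfrak{F}$.

By \autoref{lem_notGT}, no member of $\mathfrak{F}$ is group-theoretical. Whether $H$ belongs to $\mathfrak{F}$ only depends on $\cY_H$ up to reversing the braiding, so it is unaffected by duals, opposites, coopposites, twists and Morita equivalence. By \autoref{lem_noexact}, $G$ satisfies \autoref{ass_G}. Hence, \autoref{prop_descent} shows that if an extension belongs to $\mathfrak{F}$, then so does one of its two factors.

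The complement of $\mathfrak{F}$ therefore contains all group-theoretical Hopf algebras and is closed under every operation in \autoref{def_constructible}. It contains all weakly constructible Hopf algebras, which proves (1).

\smallskip

\noindent
\emph{Condensation:} Start with $H=H(n,p)$. Suppose that some Hopf algebra Morita equivalent to $H$ is not simple. It lies in $\mathfrak{F}$ and has the same dimension as $H$. Apply \autoref{prop_descent} to one of its proper, nontrivial normal Hopf subalgebras, and replace $H$ by the factor $H'$. This factor lies in $\mathfrak{F}$ and has smaller dimension. After finitely many steps, we arrive at some $H_0\in\mathfrak{F}$ such that every Hopf algebra Morita equivalent to $H_0$ is simple.

As a member of $\mathfrak{F}$, the Hopf algebra $H_0$ is not group-theoretical. If $\cY_{H_0}$ is a nonmetabolic gauging of $A'$, then $A'\neq0$ and $(\dim H_0)^2=|G|^2|A'|$. Hence, $\dim H_0=p^j|G|$ with $1\leq j\leq2m=n!/8$. This proves (2).
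\end{proof}


\end{document}
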